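\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
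\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\begin{document}

\title{A Kunz theorem for normal monoid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A35, Secondary 14M25, 13A18, 13C20}

\begin{abstract}
We prove that a complete normal local domain of characteristic $p>0$ with algebraically closed residue field is a toric singularity if and only if its Frobenius pushforwards are direct sums of modules of rank one. The proof is an induction on a stronger statement, which uses Frobenius to decide when finitely many valuations are simultaneously monomial. As applications, we extend Achinger's characterization of smooth toric varieties to normal varieties, using only the powers of one ample line bundle, and we classify the non-Gorenstein singularities of $F$-signature $1/2$.
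\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $R$ be a complete local domain with coefficient field $k$. We write $F^e_*R$ for the ring $R$ regarded as a module over itself through the $e$th power of Frobenius. By a theorem of Kunz \cite{Kunz}, $R$ is regular exactly when these modules are free. Monoid algebras have the next best property. Sorting the monomials by their exponents modulo $p^e$ decomposes $F^e_*R$ into modules of rank one. This decomposition is the reason that their $F$-singularities can be computed, as is done for seminormal monoids by Hering and Tucker \cite{HT}. The purpose of this paper is to show that no other normal singularity has such a decomposition.

The summands for a normal monoid algebra were described by Smith and Van den Bergh \cite{SVdB} and by Bruns and Gubeladze \cite{BG}, and those for a smooth toric variety by Thomsen \cite{Thomsen} and B{\o}gvad \cite{Bogvad}. The closest earlier result in the opposite direction is due to Achinger \cite{Achinger}: a smooth projective variety is toric if the Frobenius pushforward of \emph{every} line bundle is a sum of line bundles. His hypothesis says that Frobenius is flat on the Cox ring, so that Kunz's theorem applies there. He also asks what follows from a decomposition of the pushforwards of the structure sheaf alone. When the canonical class is pseudo-effective this leads to ordinary abelian varieties, by Sannai and Tanaka \cite{ST} and Ejiri and Sannai \cite{ES}. In characteristic zero, toric varieties and toric singularities have been characterized by the existence of a large boundary divisor \cite{BMSZ,MS}.

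Let $M$ be a lattice, let $C\subset M_\R$ be a pointed rational polyhedral cone of full dimension, and put $S=C\cap M$. We denote by $k[[S]]$ the ring of formal series in the monomials $\chi^u$ with $u\in S$, and we call $R$ \emph{toric} if it is isomorphic to such a ring. Our main result settles the local form of Achinger's question.

\begin{theorem}\label{thm:main}
Let $R$ be a complete normal local domain with coefficient field $k$. The following are equivalent.
\begin{enumerate}
\item $R$ is toric.
\item $F^e_*R$ is a direct sum of modules of rank one for every $e>0$.
\item $F^e_*R$ is a direct sum of modules of rank one for infinitely many $e$.
\end{enumerate}
\end{theorem}

We do not assume that $R$ is strongly $F$-regular or $\mathbb Q$-Gorenstein, or that its class group or Cox ring is finitely generated. We also assume nothing about the pushforwards of divisorial ideals. The last point is the main difficulty. The pushforward of the Cox ring has one piece for each element of $\Cl(R)/p^e\Cl(R)$, and (2) asserts the freeness of only one of these pieces.

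The proof requires a version for valuations. Put $K=\Frac R$ and $q=p^e$. By a \emph{valuation} we mean a nonzero valuation $v\colon K^\times\to\Z$ that is nonnegative on $R$. It need not be surjective. A basis $(f_a)$ of $K$ over $K^q$ is \emph{adapted} to $v$ if
\begin{equation}\label{eq:adapted}
\Bigl\lfloor \tfrac1q\, v\Bigl(\sum_a c_a^qf_a\Bigr)\Bigr\rfloor=\min_a\Bigl(v(c_a)+\bigl\lfloor \tfrac1q\, v(f_a)\bigr\rfloor\Bigr)\qquad\text{for all }c_a\in K.
\end{equation}
A valuation on $k[[S]]$ is \emph{monomial} if its value on a series is the least value of a monomial occurring in the series.

\begin{theorem}\label{thm:valuations}
Let $R$ be as in Theorem \ref{thm:main}, and let $v_1,\dots,v_r$ be valuations. There is an isomorphism $R\cong k[[S]]$ under which all the $v_i$ are monomial if and only if, for every $q$, some basis of $K$ over $K^q$ is adapted to $v_1,\dots,v_r$ and to $\ord_P$ for all height one primes $P$ of $R$.
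\end{theorem}

See Section \ref{sec:cox} for the proofs. We show that the Cox ring $A$ is regular by splitting off one minimal generator $x$ at a time. The quotient $A/xA$ inherits the hypothesis, and it defines a family of valuations in one dimension less. By induction the relevant members of this family are monomial. Zariski's factorization theorem then produces a ring section of $A\to A/xA$. The use of the Cox ring follows \cite{Achinger}, and lifting coordinates from a toric divisor is also a step in \cite{MS}.

In Section \ref{sec:applications} we deduce three consequences. The first contains Achinger's theorem.

\begin{corollary}\label{cor:global}
\mbox{}
\begin{enumerate}
\item Let $X$ be a normal projective variety over $k$ with an ample line bundle $L$. Then $X$ is toric if and only if $F^e_*(L^j)$ is a direct sum of sheaves of rank one for all $e>0$ and $0\le j<p^e$.
\item Let $R$ be as in Theorem \ref{thm:main}, and let $X\to\Spec R$ be projective and birational with $X$ normal. If every $F^e_*\cO_X$ is a direct sum of sheaves of rank one, then there is an isomorphism $R\cong k[[S]]$ under which $X$ is the blow-up of a monomial ideal.
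\end{enumerate}
\end{corollary}

Achinger's original question, about $F^e_*\cO_X$ alone on a projective variety, is not resolved here.

A ring that is not Gorenstein has $F$-signature at most $1/2$. Jeffries, Nakajima, Smirnov, Watanabe and Yoshida \cite{JNSWY} identified the rings attaining this bound among $\mathbb Q$-Gorenstein rings and among toric rings. We remove these hypotheses.

\begin{corollary}\label{cor:half}
Let $R$ be a complete local domain with coefficient field $k$ that is not Gorenstein. Then $s(R)=1/2$ if and only if
\[
R\cong k[[y_1,\dots,y_n]]^{(2)}[[y_{n+1},\dots,y_d]]
\]
for some odd $n$ with $3\le n\le d$. Here the superscript denotes the second Veronese subring.
\end{corollary}

For an $F$-split seminormal monoid algebra, Hering and Tucker show that the splitting prime is the ideal of a face \cite[Theorem 1.2]{HT}. Their formula for the $F$-splitting ratio involves two normal monoids, that of the normalization and that of this face. Both can be recovered from Frobenius.

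\begin{corollary}\label{cor:nonnormal}
Let $R$ be an $F$-split complete local domain with coefficient field $k$ and splitting prime $\fp$. If every $F^e_*R$ is a direct sum of modules of rank one, then the normalization $\overline R$ and the quotient $R/\fp$ are toric.
\end{corollary}

We close the introduction with an example.

\begin{example}
Let $R=k[[a,b,s,t]]/(ab-f(s,t))$. For $f=st$ this ring is toric, and $F^e_*R$ is a sum of copies of $R$, $(a,s)$ and $(a,t)$. For $f=st(s+t)$ it is a normal isolated singularity that is not toric. Indeed, a three-dimensional toric hypersurface with tangent cone $ab=0$ has the form $ab=s^it^j$ with $i+j\ge3$, and so is singular along a curve. Theorem \ref{thm:main} shows that in this case $F^e_*R$ has an indecomposable summand of rank at least two for all large $e$, in every characteristic.
\end{example}

\section{Preliminaries}\label{sec:prelim}

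Until Section \ref{sec:applications}, $(R,\fm)$ is a complete normal local domain of dimension $d$ with coefficient field $k$ and fraction field $K$, and $q=p^e$.

\subsection{Adapted bases and monomials}\label{sec:monomials}
Multiplying the elements of a basis by $q$th powers does not affect \eqref{eq:adapted}. A basis adapted to a positive integer multiple $mv$ is adapted to $v$, as one sees by dividing \eqref{eq:adapted} by $m$ and rounding down.

\begin{lemma}\label{lem:adapted}
Let $v$ be a surjective valuation with valuation ring $V$. A basis $(f_a)$ is adapted to $v$ if and only if $V=\bigoplus_a(V\cap K^qf_a)$. In particular, $F^e_*R$ is a direct sum of modules of rank one if and only if some basis is adapted to $\ord_P$ for all height one primes $P$.
\end{lemma}

\begin{proof}
For a uniformizer $\pi$, we have $\floor{v(f)/q}\ge j$ if and only if $\pi^{-qj}f\in V$. This gives the first assertion. The equality $R=\bigoplus_a(R\cap K^qf_a)$ localizes, and it follows from its localizations since $R=\bigcap_PR_P$.
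\end{proof}

Now let $R=k[[S]]$. The monomial valuations are given by $v(\chi^u)=\langle u,n_v\rangle$, where $n_v$ is a nonzero lattice point of the dual cone of $C$. The height one primes containing a monomial correspond to the facets of $C$. We call them the \emph{monomial primes}.

Let $u$ run over representatives of $M/qM$. Sorting exponents gives $R=\bigoplus_u(R\cap K^q\chi^u)$, so the basis $(\chi^u)$ is adapted to every $\ord_P$. It is also adapted to every monomial valuation, because for $c_u\in R$ the series $c_u^q\chi^u$ have disjoint supports.

Consider a fractional ideal defined by lower bounds for finitely many monomial valuations, including one for each facet, together with the conditions $\ord_Q\ge0$ for all non-monomial height one primes $Q$. It is generated by monomials, as we see after multiplying it into $R$ by a monomial. If it is principal, then one of these monomials generates it. Hence an element of $K^\times$ whose divisor involves only monomial primes is a unit times a monomial.

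\begin{lemma}\label{lem:floors}
Let $\cT$ be a finite set of monomial valuations. The vectors $(\floor{w(\chi^u)/q})_{w\in\cT}$, for $u\in M$ and $q$ a power of $p$, generate $\Z^{\cT}$.
\end{lemma}

\begin{proof}
Fix $w\in\cT$. Choose $u_0\in M_\R$ such that $\langle u_0,n_w\rangle=1$, and $\langle u_0,n_{w'}\rangle\notin\Z$ for all $w'\in\cT$ not proportional to $w$. Take two points of $M[1/p]$ close to $u_0$, on opposite sides of the hyperplane $\langle\,\cdot\,,n_w\rangle=1$. Their vectors differ by the sum of the standard basis vectors indexed by $\cT\cap\{w,2w,3w,\dots\}$. Descending induction along each ray now yields every standard basis vector.
\end{proof}

\subsection{Graded rings used in Sections \ref{sec:systems} and \ref{sec:cox}}\label{sec:graded}
Let $G$ be a free abelian group, possibly of infinite rank.

\begin{definition}
A $G$-graded domain $B$ is \emph{admissible} if $B_0$ is a complete Noetherian local ring with coefficient field $k$, and every $B_D$ is a nonzero finitely generated $B_0$-module.
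\end{definition}

The homogeneous nonunits of an admissible ring span its unique maximal homogeneous ideal $\fn$. Choose a group $U$ of homogeneous units containing exactly one unit in each degree in which there is a unit, and put $\Lambda=k[U]$. Then $B=\Lambda\oplus\fn$, and all graded $\Lambda$-modules are free. The usual consequences of Nakayama's lemma hold. Thus a graded direct summand of a finite graded free module $N$ is free, and a homogeneous element of $N\smallsetminus\fn N$ is part of a homogeneous basis. The degrees of such a basis are unique up to order and up to degrees of units.

A \emph{homogeneous fraction} is a quotient of nonzero homogeneous elements. Since no $B_D$ vanishes, the denominator can always be taken in $B_0$. For a homogeneous prime $\fq$, we write $B_{[\fq]}$ for the graded ring obtained by inverting the homogeneous elements outside $\fq$. For a subset $H\subset G$ we put $B_H=\bigoplus_{D\in H}B_D$. If $H$ is a subgroup, then $B_H$ is admissible and is a direct summand of $B$, so it is Noetherian if $B$ is.

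Suppose $B$ is Noetherian, and let $y_1,\dots,y_n\in\fn$ be homogeneous. Let $\Lambda\{Y_1,\dots,Y_n\}$ be the graded domain whose part of degree $D$ consists of all formal series $\sum\lambda_aY^a$ with every term of degree $D$, where $\deg Y_i=\deg y_i$. By Krull's intersection theorem and Chevalley's lemma (recalled below), the modules $(\fn^j)_D$ tend to zero in the adic topology of $B_D$. We therefore have an evaluation map
\[
\Lambda\{Y_1,\dots,Y_n\}\longrightarrow B,\qquad Y_i\mapsto y_i.
\]
It is surjective if the $y_i$ generate $\fn$. In that case it is bijective if and only if they form a regular sequence, and we then say that $B$ is \emph{regular} and write $B=\Lambda\{y_1,\dots,y_n\}$. If $B$ is regular, then $B_\fn$ is a regular local ring. By Nakayama's lemma every homogeneous height one prime of $B$ is then generated by a homogeneous element.

For a graded $B$-module $N$, define a graded module $\Phi^eN$ by
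\[
(\Phi^eN)_D=N_{qD},\qquad b\cdot\xi=b^q\xi.
\]
This is the part of $F^e_*N$ in degrees divisible by $q$. The functor $\Phi^e$ is exact, and $\Phi^{e'}\Phi^e=\Phi^{e+e'}$. We say that $B$ is \emph{$\Phi$-free} if $\Phi^eB$ is a finite graded free module for every $e>0$.

\subsection{Three classical results}
Chevalley's lemma says that, in a finitely generated module over a complete local ring, a decreasing sequence of submodules with zero intersection tends to zero in the adic topology. The next statement combines Rees's formula for the multiplicity $e(R/fR)$ as a linear combination of divisorial valuations of $f$ \cite{Rees61} with his form of Izumi's theorem \cite{Rees89} (see also \cite{HS}).

\begin{theorem}[Rees]\label{thm:rees}
There is a constant $c$ such that $e(R/fR)\le cn$ for all $n$ and all $f\in\fm\smallsetminus\fm^n$. In particular, $\sum_P\ord_P(f)\le cn$ for such $f$.
\end{theorem}

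\begin{theorem}[{Zariski, Abhyankar \cite[Theorem 3]{Abhyankar}}]\label{thm:zariski}
If a two-dimensional regular local ring dominates another one with the same fraction field, then it is obtained from it by a finite sequence of local quadratic transformations.
\end{theorem}

\section{Systems of valuations}\label{sec:systems}

Restricting to a divisor introduces valuations that are exceptional or not surjective, even if there were none to begin with. The following notion accommodates both.

\begin{definition}
A \emph{system} over $R$ is a set $\cV$ of valuations that contains a multiple of $\ord_P$ for every height one prime $P$, and in which all but finitely many members have the form $\ord_P$. The remaining members are \emph{special}. A member is \emph{exceptional} if it is not a multiple of any $\ord_P$. The system is \emph{separated} if no two members are proportional. It is \emph{diagonalizable} if for every $q$ some basis of $K$ over $K^q$ is adapted to all its members.
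\end{definition}

Let $\Div(\cV)$ be the free abelian group on symbols $[v]$ for $v\in\cV$. Put $\dv f=\sum_vv(f)[v]$, and let $\Cl(\cV)$ be the quotient of $\Div(\cV)$ by these principal divisors. For $D=\sum D_v[v]$, the set
\[
\cO(D)=\{f\in K\mid v(f)+D_v\ge0\text{ for all }v\in\cV\}
\]
is a nonzero fractional ideal, and $\cO(0)=R$. Choose a subgroup $G\subset\Div(\cV)$ mapping onto $\Cl(\cV)$. We call the admissible ring
\[
A=\bigoplus_{D\in G}\cO(D)\,t^D\subset K[G]
\]
a \emph{Cox ring} of $\cV$.

To a nonzero element $ft^D$ we attach the effective divisor $\dv f+D$. Every effective divisor arises in this way, and divisibility of homogeneous elements corresponds to inequality of divisors. Hence each $v\in\cV$ gives a homogeneous prime element $y_v$ with divisor $[v]$, and every nonzero homogeneous element is a unit times a product of these primes. The $y_v$-adic valuation $\ord_{y_v}$ of $\Frac A$ restricts to $v$ on $K$. Every homogeneous element of $\fn\smallsetminus\fn^2$ is prime.

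\begin{lemma}\label{lem:basic}
Let $A$ be a Cox ring of a system $\cV$.
\begin{enumerate}
\item Given $D$ and $n$, we have $(\fn^j)_D\subset\fm^nA_D$ for $j\gg0$.
\item If $\cV$ is separated and $v=m\ord_P\in\cV$, then $A_D\not\subset y_vA$ if and only if $m$ divides $D_v$.
\item If $\cV$ is diagonalizable, then $A$ is $\Phi$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ideal $(\fn^j)_0$ is generated by elements $f$ with $\sum_vv(f)\ge j$. For large $j$, either $\sum_P\ord_P(f)$ is large, or $v(f)$ is large for one of the finitely many special $v$. So $f\in\fm^n$, by Theorem \ref{thm:rees} in the first case and by Chevalley's lemma in the second. For general $D$, embed $A_D$ in $R$ by multiplying with a nonzero element of $A_{-D}$, and apply the Artin--Rees lemma.

(2) The condition is necessary since $v$ takes values in $m\Z$. If it holds, choose $f$ with $v(f)=-D_v$. The center on $R$ of any other member of $\cV$ is not contained in $P$. We can therefore multiply $f$ into $\cO(D)$ by an element of $R\smallsetminus P$.

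(3) Let $(f_a)$ be an adapted basis and put $D_a=\floor{\frac1q\dv f_a}$. After multiplying $f_a$ by a $q$th power we have $D_a\in G$. By \eqref{eq:adapted}, the element $\sum c_a^qf_a$ lies in $\cO(qD)$ if and only if $c_a\in\cO(D+D_a)$ for all $a$. Thus
\begin{equation}\label{eq:summands}
\Phi^eA\cong\bigoplus_aA(D_a).
\end{equation}
This module is finite and free.
\end{proof}

We also need to pass in the other direction, from rings to systems.

\begin{proposition}\label{prop:tosystem}
Let $B$ be a Noetherian $\Phi$-free admissible ring, graded by a finitely generated group. Then $B$ and $B_0$ are normal. As $\fq$ runs over the homogeneous height one primes of $B$, the restrictions of the valuations $\ord_\fq$ to $\Frac B_0$ form a diagonalizable system over $B_0$.
\end{proposition}

Different primes $\fq$ may have the same restriction.

\begin{proof}
The normalization of $B$ is graded, so let $h$ be a homogeneous fraction that is integral over $B$. There is a nonzero $c\in B_0$ with $ch^j\in B$ for all $j\ge 0$. For large $q$ we have $c\notin\fn^q$, so $c$ is part of a basis of $\Phi^eB$. Choose a $B$-linear map $\phi\colon\Phi^eB\to B$ with $\phi(c)=1$. Then $h=\phi(ch^q)\in B$. Hence $B$ is normal, and so is $B_0=B\cap\Frac B_0$.

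Each $\fq$ meets $B_0$ nontrivially, so the restriction of $\ord_\fq$ is nonzero. Choose nonzero elements whose degrees are the members of a basis of the grading group and their negatives, and let $c'\in B_0$ be their product. Then $B[1/c']$ is a Laurent polynomial ring over $B_0[1/c']$. So, except for the finitely many $\fq$ containing $c'$, the restriction is $\ord_Q$ for a height one prime $Q$ of $B_0$. The restrictions form a family of finite character defining the Krull domain $B_0$. Such a family contains a multiple of every $\ord_Q$. We therefore have a system.

Let $b_a\in B_{qE_a}$ be a basis of $\Phi^eB$. Choose nonzero $s_a\in B_{E_a}$ and put $f_a=b_a/s_a^q$. Since $\Phi^e$ commutes with inverting homogeneous elements, the $f_a$ are a basis of $\Frac B_0$ over its subfield of $q$th powers, and the $b_a$ are a basis of $\Phi^eB_{[\fq]}$. Let $f=\sum c_a^qf_a$ and let $h$ be a homogeneous fraction. Then $h^qf\in B_{[\fq]}$ if and only if $hc_a/s_a\in B_{[\fq]}$ for all $a$. As $\ord_\fq(h)$ takes every integer value, this says that
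\[
\floor{\ord_\fq(f)/q}=\min_a\bigl(\ord_\fq(c_a)-\ord_\fq(s_a)\bigr).
\]
The case $f=f_a$ gives $-\ord_\fq(s_a)=\floor{\ord_\fq(f_a)/q}$, and \eqref{eq:adapted} follows.
\end{proof}

\section{The Cox ring of a diagonalizable system}\label{sec:cox}

In this section we prove the following statement by induction on $d=\dim R$.

\begin{theorem}\label{thm:systems}
Let $\cV$ be a diagonalizable system over $R$. Then there is an isomorphism $R\cong k[[S]]$ such that every special member of $\cV$ is monomial and the monomial primes generate $\Cl(R)$.
\end{theorem}

The case $d=0$ is trivial, so let $d\ge1$. Choose one member of $\cV$ from each proportionality class, taking a special one whenever possible. It suffices to prove the theorem for the resulting system. We therefore assume throughout this section that $\cV$ is separated and diagonalizable, and we let $A$ be a Cox ring of $\cV$.

\subsection{Restriction to a minimal generator}
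Let $x\in\fn\smallsetminus\fn^2$ be homogeneous of degree $E$. Its divisor is $[v]$ for some $v\in\cV$. Suppose that $v$ is not exceptional, say $v=m\ord_P$, so that $xA\cap R=P$. Choose a graded complement to $\Lambda x$ in $\fn/\fn^2$, and let $\fa\subset\fn$ be its preimage. Then
\begin{equation}\label{eq:colon}
\fn=xA+\fa\qquad\text{and}\qquad(\fa:x)=\fn.
\end{equation}
The next proof adapts the argument of Lech \cite{Lech} that underlies Kunz's theorem. The elements $s$ and $s'$ keep the computation inside $\Phi^eA$.

\begin{lemma}\label{lem:summand}
Let $s\in A_{mE}$ and $s'\in A_{-mE}$, and suppose that $q\ge m$ and $ss'\notin P+(\fn^q)_0$. Then $A(-E)$ is a direct summand of $\Phi^eA$. Moreover, such $s$, $s'$ and $q$ exist.
\end{lemma}

\begin{proof}
Put $N=\Phi^eA$ and $b=sx^{q-m}\in A_{qE}=N_E$. It suffices to show that $b\notin\fn N$. Otherwise, by \eqref{eq:colon}, there is $c\in R$ with $b-x^qc\in\fa N$. Ring multiplication by $r=s'x^m\in P$ is an $A$-linear endomorphism of $N$. Applying it gives
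\[
x^q(ss'-cr)\in\fa N.
\]
Since $N$ is free, \eqref{eq:colon} implies $ss'-cr\in(\fn N)_0\subset(\fn^q)_0$. This contradicts the hypothesis.

By Lemma \ref{lem:basic}(2) we can choose $s,s'\notin xA$, so that $ss'\notin P$. Lemma \ref{lem:basic}(1) shows that every large $q$ then works.
\end{proof}

Let $G_v=\{D\in G\mid m\text{ divides }D_v\}$. By Lemma \ref{lem:basic}(2), the quotient $A/xA$ is an admissible $G_v$-graded ring, whose part of degree zero is $R/P$.

\begin{proposition}\label{prop:restrict}
The $G_v$-graded ring $A/xA$ is $\Phi$-free.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:summand}, $A(-E)$ is a summand of some $\Phi^{e_0}A$. So for every $e$ the module $N'=\Phi^e(A(-E))$ is a summand of $\Phi^{e+e_0}A$, and hence is finite and free. With $N=\Phi^eA$ we have an exact sequence of $G$-graded modules
\[
0\longrightarrow N'\stackrel{\alpha}{\longrightarrow}N\longrightarrow\Phi^e(A/xA)\longrightarrow0.
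\]
The cokernel is killed by $x$, so $\alpha$ is a square matrix. After splitting off an isomorphism, we may assume that its entries lie in $\fn$. Write $\alpha\equiv x\alpha_1$ modulo $\fa$, and choose a homogeneous map $\beta$ with $\alpha\beta=x\cdot\mathrm{id}$. By \eqref{eq:colon} we have $\alpha_1\beta\equiv\mathrm{id}$ modulo $\fn$. So $\beta$ is invertible, and $\alpha(N')=xN$.

Thus the cokernel is free over $A/xA$. Its part in degrees $G_v$ is a direct summand, and this is the module that we had to prove free.
\end{proof}

\subsection{Finite generation}
To bound the degrees of the minimal generators, we make $q$ in Lemma \ref{lem:summand} independent of $x$. The following lemma is a variant of the standard construction of test elements.

\begin{lemma}\label{lem:trace}
There is an ideal $J\subset R$, contained in no height one prime, such that $J\subset A_EA_{-E}$ whenever $E$ is the degree of an element $y_v\notin\fn^2$ with $v$ not special.
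\end{lemma}

\begin{proof}
Let $\cV^\circ$ be obtained from $\cV$ by rescaling each member to be surjective, and let $A^\circ$ be its Cox ring graded by all of $\Div(\cV^\circ)$. Bases adapted to $\cV$ are adapted to $\cV^\circ$, so $A^\circ$ is $\Phi$-free. Say that an endomorphism of a graded $A^\circ$-module \emph{factors} if it factors, by maps of degree zero, through a finite sum of copies of $A^\circ$. The action of $c\in R$ on $A^\circ(D)$ factors if and only if $c\in A^\circ_DA^\circ_{-D}$. By Lemma \ref{lem:basic}(2), this ideal lies in no height one prime. The same is therefore true of the ideal $\fc$ of those $c\in R$ whose action on $\Phi^1A^\circ$ factors.

We claim that for $c\in\fc$ the action of $c^2$ on $\Phi^eA^\circ$ factors for all $e\ge1$. This action is ring multiplication by $c^{2q}$. If it factors, then applying $\Phi^1$ shows that ring multiplication by $c^{2q}$ on $\Phi^{e+1}A^\circ$ passes through a finite sum of copies of $\Phi^1A^\circ$. Composing with the action of $c$, we find that ring multiplication by $c^{(p+2)q}$ factors. Since $p+2\le2p$, so does ring multiplication by $c^{2pq}$, which is the action of $c^2$. The claim follows by induction.

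Put $J=(c^2\mid c\in\fc)$, and let $v$ be as in the statement. By Lemma \ref{lem:summand} and \eqref{eq:summands}, some basis adapted to $\cV$ has an element $f$ with $\floor{\frac1q\dv f}$ linearly equivalent to $-[v]$. After multiplying $f$ by a $q$th power, we have $\floor{\frac1q\dv f}=-[v]$. The same equality then holds for $\cV^\circ$, so $A^\circ(-[v])$ is a summand of $\Phi^eA^\circ$. The claim gives $J\subset\cO([v])\cO(-[v])$. These two fractional ideals are the same for $\cV^\circ$ as for $\cV$, and their product is $A_EA_{-E}$.
\end{proof}

\begin{proposition}\label{prop:fg}
The group $\Cl(\cV)$ is finitely generated. If $G$ is finitely generated, then $A$ is a finitely generated $R$-algebra.
\end{proposition}

\begin{proof}
For every height one prime $P$, the length of $R/(P+\fm^n)$ is at least $\binom{n+d-2}{d-1}$. The length of $R/(J+\fm^n)$ is $O(n^{d-2})$, and is zero if $d=1$. So there is an $n$ such that $J\not\subset P+\fm^n$ for all $P$. Fix $q$ with $(\fn^q)_0\subset\fm^n$.

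By Lemmas \ref{lem:trace} and \ref{lem:summand}, if $y_v\notin\fn^2$ and $v$ is not special, then $A(-\deg y_v)$ is a summand of the fixed module $\Phi^eA$. There are only finitely many special $v$. Hence the degrees of $\fn/\fn^2$ lie in finitely many classes of $\Cl(\cV)$. Each graded piece has finite dimension over $k$, so finitely many homogeneous elements $y_1,\dots,y_r$ span $\fn/\fn^2$ over $\Lambda$.

It follows that $A=\Lambda[y_1,\dots,y_r]+\fn^j$ for all $j$. By Lemma \ref{lem:basic}(1) and Nakayama's lemma, $A$ is generated over $R$ by $U$ and the $y_i$. Since no $A_D$ is zero, the degrees of the $y_i$ generate $\Cl(\cV)$. Finally, $U$ embeds in $G$.
\end{proof}

From now on $G$ is finitely generated, so that $A$ is Noetherian.

\subsection{Splitting off a minimal generator}
The induction hypothesis is used in the following proposition and nowhere else.

\begin{proposition}\label{prop:section}
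Assume Theorem \ref{thm:systems} in dimension $d-1$. Let $x\in\fn\smallsetminus\fn^2$ be homogeneous with divisor $[v]$, where $v$ is not exceptional. Then $A\to A/xA$ has a section that is a homomorphism of graded rings.
\end{proposition}

Put $B=A/xA$ and $v=m\ord_P$. The subring $A_{G_v}$ is a Noetherian Cox ring of the system in which $v$ is replaced by $\ord_P$. Its prime element for $\ord_P$ is $x^m$, and the quotient by this element is again $B$. It suffices to find a section with values in this subring, so we assume that $m=1$. The hypothesis $x\notin\fn^2$ will be used only through the conclusion of Proposition \ref{prop:restrict}, that $B$ is $\Phi$-free.

By Proposition \ref{prop:tosystem}, $B$ is normal and determines a diagonalizable system $\cW$ over $R_1=R/P$. We write $\fq\mapsto w$ if $\fq$ is a homogeneous height one prime of $B$ and $\ord_\fq$ restricts to $w\in\cW$. Fix an isomorphism $R_1\cong k[[S_1]]$ as in Theorem \ref{thm:systems}, with lattice $M_1$. Let $\cT\subset\cW$ be the finite set of monomial members. The other members of $\cW$ are the valuations $\ord_Q$ with $Q$ not monomial, and they vanish on all monomials.

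We divide the proof into three lemmas. The first finds a regular subring of $B$.

\begin{lemma}\label{lem:subring}
There is a subgroup $H\subset G$, containing the degrees of the units, such that $B'=B_H$ has the following properties.
\begin{enumerate}
\item For each $w\in\cW$ there is a homogeneous prime element $g_w\in B'$ such that, whenever $\fq\mapsto w$, the valuation $\ord_\fq$ restricts to the $g_w$-adic valuation of $B'$. In particular, $\ord_\fq(g_w)=1$.
\item $B'$ is regular.
\item For each $D\in G$ there is a homogeneous element $s_D\in B_{D+H}$ such that $B_{jD+H}=B's_D^j$ for all $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\in\cW$, consider the divisor $Z_w=\sum_{\fq\mapsto w}\fq$ on $\Spec B$. Let $u$ run over any set of representatives of $M_1/qM_1$. A homogeneous fraction of degree $qD$ can be written uniquely as $\sum_uh_u^q\chi^u$, where each $h_u$ is zero or a homogeneous fraction of degree $D$. The monomial basis is adapted to $\cW$. So this sum lies in $B$ if and only if, for every nonzero $h_u$, the divisor
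\[
\dv_B(h_u)+\sum_{w\in\cT}\floor{w(\chi^u)/q}\,Z_w
\]
is effective. This exhibits $\Phi^eB$ as a direct sum of graded divisorial ideals. Since $\Phi^eB$ is free, each of these ideals has a homogeneous generator. By Lemma \ref{lem:floors}, for every $w\in\cT$ there is then a homogeneous $\tau_w\in B$ with divisor $Z_w$. Let $H$ be generated by the degrees of the $\tau_w$ and of the units.

(1) A homogeneous fraction with degree in $H$ has the form $\epsilon f\tau^a$ with $\epsilon\in U$, $f\in\Frac R_1$ and $a\in\Z^\cT$. Its divisor is $\sum_w(w(f)+a_w)Z_w$, where $a_w=0$ for $w\notin\cT$. So it suffices to find $g_w\in B'$ with divisor $Z_w$. For $w\in\cT$ take $g_w=\tau_w$. Otherwise $w=\ord_Q$. Since the monomial primes generate $\Cl(R_1)$, there is an $f$ whose divisor on $\Spec R_1$ is $Q$ plus a combination of monomial primes. Take $g_w=f\prod_{w'\in\cT}\tau_{w'}^{-w'(f)}$.

(2) For fixed $\epsilon$ and $a$, the elements $f$ with $\epsilon f\tau^a\in B$ form a fractional ideal generated by monomials, by Section \ref{sec:monomials}. Comparing divisors shows that $\chi^u$ is a unit times $\prod\tau_w^{w(\chi^u)}$. Hence each graded piece of $B'$ is generated over $R_1$ by units times monomials in the $\tau_w$ with nonnegative exponents. The maximal ideal of $R_1$ is generated by nonconstant such monomials. So the $\tau_w$ generate the maximal homogeneous ideal of $B'$.

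It remains to see that a nonzero homogeneous series $\sum\lambda_a\tau^a$ has nonzero sum. Divide it by one of its terms. By Section \ref{sec:monomials}, each term becomes a unit of $R_1$ times a monomial $\chi^{u_a}$. The $u_a$ are distinct and lie in a translate of $S_1$. Choose a real linear form that is injective on $M_1$ and positive on $S_1\smallsetminus\{0\}$. The monomial $\chi^{u_a}$ with the smallest value cannot cancel.

(3) Take a nonzero $s\in B_D$. Put $\mu_w=\min_{\fq\mapsto w}\ord_\fq(s)$ and $s_D=s\prod_wg_w^{-\mu_w}\in B$. Over every $w$ there is a prime $\fq$ with $\ord_\fq(s_D)=0$. Suppose that $hs_D^j\in B$ for a homogeneous fraction $h$ with degree in $H$. Then the coefficient of every $Z_w$ in the divisor of $h$ is nonnegative, so $h\in B'$.
\end{proof}

Put $A'=A_H$. Lifting the $\tau_w$ to homogeneous elements of $A'$ gives a graded ring section of $A'\to B'=\Lambda\{\tau_w\mid w\in\cT\}$. We use it to regard $B'$ as a subring of $A'$. Let $\tilde s\in A$ be a homogeneous lift of $s_{-E}$, where $E=\deg x$, and put
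\[
z=x\tilde s\in A'.
\]

\begin{lemma}\label{lem:expansion}
Every homogeneous element $f\in A'$ has a unique convergent expansion $f=\sum_{j\ge0}f_jz^j$, with $f_j\in B'$ and all terms of the same degree as $f$. Consequently $A'\cap xA=zA'$, and $A'$ is regular.
\end{lemma}

\begin{proof}
We have $A'\cap x^jA=x^jA_{-jE+H}$. By Lemma \ref{lem:subring}(3), its quotient by $A'\cap x^{j+1}A$ is a free $B'$-module with basis $z^j$. This determines the $f_j$ successively, and the series converges by Lemma \ref{lem:basic}(1). It follows that $A'\cap xA=zA'$. Since $A'/zA'=B'$ is regular, so is $A'$.
\end{proof}

We next determine how the prime divisors of $A$ lie over the regular ring $A'$.

\begin{lemma}\label{lem:types}
Let $y$ be a homogeneous prime element of $A$. The restriction $\nu$ of $\ord_y$ to $\Frac A'$ is of one of the following two types.
\begin{enumerate}
\item[(a)] $\nu=\ord_h$ for a homogeneous prime element $h$ of $A'$.
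\item[(b)] There are a homogeneous prime element $g$ of $B'$ and an integer $b\ge1$ such that, for all homogeneous $\sum_jf_jz^j\in A'$,
\begin{equation}\label{eq:typeb}
\nu\Bigl(\sum_jf_jz^j\Bigr)=\min_j\bigl(\ord_g(f_j)+bj\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:expansion}, $\ord_x$ restricts to $\ord_z$. So suppose that $y$ is not an associate of $x$. Its image in $B$ is a nonzero nonunit, and hence lies in a homogeneous height one prime $\fq$. Let $\fq\mapsto w$ and $g=g_w$. Let $\mathfrak Q\subset A$ be the preimage of $\fq$, and put $O=A_{[\mathfrak Q]}$. By Lemma \ref{lem:subring}(1), the maximal homogeneous ideal of $O$ is $(x,g)$, and $\mathfrak Q\cap A'=(z,g)$.

Dividing a nonzero homogeneous element of $B$ by a suitable power of $g$ gives a unit of $B_{[\fq]}=O/xO$, and this lifts to a homogeneous unit of $O$. So every coset of $H$ contains the degree of a unit of $O$. The homogeneous ideals of $O$ therefore correspond bijectively to those of $O_H$, and $x$ and $y$ have associates $x'$ and $y'$ that are prime elements of $O_H$. The ordinary localization $O'$ of $O_H$ at the prime $(x',g)$ is a two-dimensional regular local ring. It dominates the two-dimensional regular local ring $A'_{(z,g)}$ and has the same fraction field.

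By Theorem \ref{thm:zariski}, $O'$ is obtained from $A'_{(z,g)}$ by some number $b\ge0$ of quadratic transformations. All the intermediate rings lie in the valuation ring of $\ord_x$, and $\ord_x(z/g)=1$. So the first transform, if there is one, does not contain $g/z$. It must then be the localization of $A'[z/g]$ at $(z/g,g)$. Repeating this argument gives
\[
O'=A'[z/g^b]_{(z/g^b,\,g)}.
\]
The valuation $\nu$ is the $y'$-adic valuation of $O'$. If $b=0$ or $g\notin y'O'$, its valuation ring is the localization of $A'$ at the homogeneous prime $yA\cap A'$. This prime has height one, so it is principal, and we are in case (a).

Otherwise $b\ge1$ and $\nu$ is the $g$-adic valuation of $O'$. The ring $O'/gO'$ is a localization of the polynomial ring in $z/g^b$ over $\Frac(B'/gB')$. Let $\mu$ be the minimum in \eqref{eq:typeb}. Then $g^{-\mu}\sum f_jz^j$ lies in $O'$, and its residue modulo $g$ is a nonzero polynomial in $z/g^b$. Here the terms with $j>\mu$ sum to a multiple of $z^{\mu+1}$ in $A'$, so they do not contribute. This proves (b).
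\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:section}]
The primes of type (b) divide $z$, so up to units there are finitely many of them. Call them $\eta_1,\dots,\eta_r$, and let $\nu_i$ and $g_i$ be the corresponding valuations and elements of $B'$.

Over each homogeneous prime element $h$ of $A'$ there is exactly one prime $y$ of type (a), up to units. There is at most one, because a homogeneous prime element of $A$ is determined by the restriction of its valuation to $K\subset\Frac A'$. If there were none, $h$ would be a unit times a monomial in the $\eta_i$. It would then divide both a power of $z$ and a power of $g_1\cdots g_r$ in $A$, and hence in $A'$. This is impossible, since $z$ is prime and divides no $g_i$. We conclude that $h$ is a unit times $y\prod\eta_i^{\nu_i(h)}$.

This has two consequences. First, every homogeneous element of $A$ has the form $f\eta^{-n}$, with $f\in A'$ homogeneous and $n\in\Z^r$. Such an expression lies in $A$ exactly when $\nu_i(f)\ge n_i$ for all $i$. Second, the degrees of the $\eta_i$ are linearly independent in $G/H$. Indeed, if $\eta^n$ has degree in $H$, then it is a homogeneous fraction of $A'$ with order zero at every $h$. So it is a unit, and $n=0$.

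Consider the graded subring
\[
A''=A\cap B'[\eta_1^{\pm1},\dots,\eta_r^{\pm1}].
\]
By the second consequence, its nonzero homogeneous elements have the form $f\eta^{-n}$ with $0\ne f\in B'$. Therefore $A''\cap xA=0$. Now take any homogeneous element $f\eta^{-n}\in A$, and let $f_0\in B'$ be the constant term in the expansion of $f$. By \eqref{eq:typeb} we have $\nu_i(f_0)\ge\nu_i(f)\ge n_i$, so $f_0\eta^{-n}\in A''$. The difference $(f-f_0)\eta^{-n}$ lies in $A$ and has positive order along $x$. Thus $A=A''\oplus xA$, and the inverse of the isomorphism $A''\to B$ is the required section.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:systems}]
We first show that $A$ is regular. Suppose that $x_1,\dots,x_j\in\fn$ is a homogeneous regular sequence such that $A\to A^{(j)}=A/(x_1,\dots,x_j)$ has a graded ring section $\sigma$. For $j=0$ this is trivially so. Then $A^{(j)}$ is a domain. Let $\fn_j$ be its maximal homogeneous ideal. If $\xi\in\fn_j\smallsetminus\fn_j^2$ is homogeneous, then $\sigma(\xi)$ lies in $\fn\smallsetminus\fn^2$ and so is prime.

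Suppose that for some such $\xi$ the valuation of $x_{j+1}=\sigma(\xi)$ is not exceptional. Let $\rho\colon A/x_{j+1}A\to A$ be the section given by Proposition \ref{prop:section}. Then
\[
A^{(j)}/\xi A^{(j)}\stackrel{\sigma}{\longrightarrow}A/x_{j+1}A\stackrel{\rho}{\longrightarrow}A
\]
is a graded ring section of $A\to A^{(j+1)}$, and $x_1,\dots,x_{j+1}$ is a regular sequence. Since $A$ is Noetherian, this process stops.

When it stops, let $\xi_1,\dots,\xi_r$ be minimal homogeneous generators of $\fn_j$. The $\sigma(\xi_i)$ are the prime elements of distinct exceptional valuations. The classes of these valuations are linearly independent in $\Cl(\cV)$, since an element of $K^\times$ with order zero at every height one prime is a unit of $R$. Hence each graded piece of $\Lambda\{Y_1,\dots,Y_r\}$, with $\deg Y_i=\deg\xi_i$, involves at most one monomial in the $Y_i$. As $A^{(j)}$ is a domain, the surjection $\Lambda\{Y_1,\dots,Y_r\}\to A^{(j)}$ is injective. So $\fn$ is generated by a homogeneous regular sequence, and we may write $A=\Lambda\{y_1,\dots,y_n\}$.

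Let $M\subset K^\times$ be the group of Laurent monomials $\epsilon y^a$ of degree zero, where $\epsilon\in U$. The exponent $a$ embeds $M$ in $\Z^n$. Put $S=M\cap\N^n$. Taking degree zero in $A$ gives $R=k[[S]]$. Since $A$ is nonzero in degree $-\sum\deg y_i$, some $u_0\in S$ has all exponents positive. So $S$ is the set of lattice points of a pointed cone of full dimension in $M_\R$. The valuations $v_i\in\cV$ of the primes $y_i$ are monomial.

The degrees of the $y_i$ and of the units generate $G$. Hence $A[1/\chi^{u_0}]$ is a Laurent polynomial ring over $R[1/\chi^{u_0}]$. It follows that every member of $\cV$ other than the $v_i$ is $\ord_Q$ for a non-monomial prime $Q$. So all special members are monomial. Finally, the $[v_i]$ generate $\Cl(\cV)$. Each non-monomial $Q$ is therefore linearly equivalent on $\Spec R$ to a combination of monomial primes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:valuations}]
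If the $v_i$ are monomial, the monomial basis of Section \ref{sec:monomials} is adapted to them and to all $\ord_P$. For the converse, apply Theorem \ref{thm:systems} to the system formed by the $v_i$ and all $\ord_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:adapted}, the equivalence of (1) and (2) is the case $r=0$ of Theorem \ref{thm:valuations}. It remains to deduce (2) from (3). Let $I$ be a summand of rank one of some $F^e_*R$. For $r\in R$, restrict ring multiplication by $r$ to $I$ and project back to $I$. This defines an $R$-linear map $F^e_*R\to\End(I)=R$ sending $1$ to $1$, so $R$ is $F$-split. Therefore $F^{e'}_*R$ is a summand of $F^e_*R$ whenever $e'\le e$, and (2) follows from the Krull--Schmidt theorem.
\end{proof}

\section{Toric varieties, $F$-signature and non-normal rings}\label{sec:applications}

This section contains the proofs of the three corollaries.

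\begin{proof}[Proof of Corollary \ref{cor:global}]
(1) We may assume that $\dim X\ge1$. The section ring $R'=\bigoplus_nH^0(X,L^n)$ is a normal domain, and
\[
F^e_*R'=\bigoplus_{0\le j<q}\ \bigoplus_{n\in\Z}H^0\bigl(X,F^e_*(L^j)\otimes L^n\bigr).
\]
If $X$ is toric, then $R'$ is a monoid algebra, and its monomial decomposition splits each $F^e_*(L^j)$.

Conversely, suppose that these sheaves split. Then $F^e_*R'$ is a direct sum of graded modules of rank one. Choose a nonzero homogeneous element $f_a$ in each summand. Let $R$ be the completion of $R'$ at the vertex, which is again a normal domain. Since $F^e_*R=R\otimes_{R'}F^e_*R'$, the basis $(f_a)$ is adapted to all $\ord_P$.

Let $v$ be the valuation assigning to an element of $R$ the degree of its lowest form. For $c_a\in R$, the lowest forms of the elements $c_a^qf_a$ cannot cancel, because the $f_a$ are linearly independent over $(R')^q$. So the basis is adapted to $v$. By Theorem \ref{thm:valuations} we have $R\cong k[[S]]$ with $v$ monomial. Passing to the associated graded ring of $v$ gives $R'\cong k[S]$, graded by a linear form on $M$. Hence $X=\Proj R'$ is toric.

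(2) The prime divisors of $X$ define a system over $R$, which is diagonalizable by Lemma \ref{lem:adapted}. Choose $R\cong k[[S]]$ as in Theorem \ref{thm:systems}. A very ample divisor on $X$ is then linearly equivalent to a divisor $D$ involving only monomial valuations. By Section \ref{sec:monomials}, the fractional ideal $H^0(X,\cO_X(D))$ is generated by monomials, and $X$ is its blow-up.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:half}]
Suppose that $s(R)=1/2$. Since $s(R)>0$, the ring $R$ is strongly $F$-regular, and so normal and Cohen--Macaulay. By \cite[Theorem 1.3]{JNSWY}, an $F$-finite Cohen--Macaulay local domain that is not Gorenstein has $F$-signature $1/2$ if and only if every $F^e_*R$ is a direct sum of copies of $R$ and the canonical module $\omega$. Theorem \ref{thm:systems} now gives $R\cong k[[S]]$. Let $P_1,\dots,P_r$ be the monomial primes. Then $\Cl(R)=\Z^r/M$, and the summands of $F^e_*R$ are the divisorial ideals of the divisors $\floor{\frac1q\dv\chi^u}$.

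Taking $u/q$ small and just outside the relative interior of a facet shows that each ideal $P_i$ occurs as a summand. So each $P_i$ is isomorphic to $R$ or to $\omega$. Number the primes so that $P_1,\dots,P_n$ are those isomorphic to $\omega$. Then $n\ge1$, and the class of $\omega$ generates $\Cl(R)$. The divisor of a monomial in the interior of $C$ shows that this class is torsion. Thus $M$ has finite index in $\Z^r$, and $r=d$. The points $u/q$ are then dense in $\R^d$, so every divisor class occurs as a summand. Hence $\Cl(R)=\Z/2$, and
\[
M=\{a\in\Z^d\mid a_1+\dots+a_n\text{ is even}\}.
\]
Since $\omega\cong P_1\cap\dots\cap P_d$ is not free, $n$ is odd. Since $R$ is not regular, $n\ge3$.

Conversely, for these rings $R$ and $\omega$ are the only divisorial ideals up to isomorphism. So $s(R)=1/2$ by the theorem just quoted.
\end{proof}

Let $R$ be an $F$-split complete local domain with coefficient field $k$. Its \emph{splitting prime} $\fp$ is the largest proper ideal with $\phi(F^e_*\fp)\subset\fp$ for all $e$ and all $\phi\in\Hom_R(F^e_*R,R)$. The quotient $R/\fp$ is strongly $F$-regular, and in particular normal \cite{AE}.

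\begin{proof}[Proof of Corollary \ref{cor:nonnormal}]
Write $F^e_*R=\bigoplus_aI_a$ with $I_a=R\cap K^qf_a$. Let $\phi\colon F_*R\to R$ be a splitting, extended to $K$.

We begin with $\overline R$. Let $Q$ be a height one prime of $\overline R$ and put $V=\overline R_Q$. We claim that $R$ spans $V$ over $V^q$. This gives $V=\bigoplus_a(V\cap K^qf_a)$, so that $\overline R$ is toric by Lemma \ref{lem:adapted} and Theorem \ref{thm:main}.

If $Q$ does not contain the conductor $\fc$, then $V$ is a localization of $R$ and the claim is clear. Suppose that $\fc\subset Q$. We have $\overline R\phi(\fc)\subset\phi(\fc)\subset R$, so $\phi(\fc)\subset\fc$. Next, $\fc\,\phi(\overline R)\subset\phi(\fc)\subset\fc$, so $\phi(\overline R)\subset\overline R$. Thus $\phi$ splits $\overline R$ compatibly with $\fc$. It follows that $\fc$ is radical in $\overline R$, and that $\phi$ is compatible with its minimal prime $Q$. In particular, $R$ contains a uniformizer $\pi$ of $V$.

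Moreover, $\phi$ induces a splitting of the residue field $\ell$ of $V$, which restricts to a splitting of $\kappa=\Frac(R/(Q\cap R))$. The maps $\phi(c\,\cdot\,)$ with $c\in\kappa$ give all of $\Hom_\kappa(F_*\kappa,\kappa)$, and they extend to $\ell$. Using a dual basis, we see that $\kappa$ and $\ell^p$ are linearly disjoint over $\kappa^p$. Since $\ell/\kappa$ is finite, we have $[\ell:\ell^p]=[\kappa:\kappa^p]$. So $\ell=\ell^p\kappa$, and hence $\ell=\ell^q\kappa$. The ring $V^q[R]$ therefore maps onto $\ell$ and contains $\pi$, so it maps onto $V/\pi^qV$. Nakayama's lemma over $V^q$ proves the claim.

We turn to $R/\fp$. For $r\in R$, the map $\phi^e(r^{q-1}\,\cdot\,)$ sends $r$ to $r$. Hence $F^e_*\fp$ consists exactly of the elements that every map $F^e_*R\to R$ sends into $\fp$. This description respects direct sums. So $F^e_*(R/\fp)=\bigoplus_aI_a/I_a'$, where $I_a'$ is the set of elements that every map $I_a\to R$ sends into $\fp$. If $I_a\ne I'_a$, then $(I_a)_\fp$ maps onto $R_\fp$ and so is isomorphic to it. Each nonzero $I_a/I'_a$ is therefore a torsion-free $R/\fp$-module of rank one, and Theorem \ref{thm:main} applies.
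\end{proof}

The next example shows that normality cannot simply be dropped from Theorem \ref{thm:main}, even if arbitrary monoids are allowed in its conclusion.

\begin{example}
Let $p\ge17$ and $R=k[[t^4,t^6+t^7]]$. The value semigroup is generated by $4$, $6$ and $13$, and the conductor is $t^{16}k[[t]]$. So $R$ is a free module over $k[[t^q]]$, which gives $F^e_*R\cong\overline R^{\oplus q}$ for every $e>0$. But $R$ is not a completed monoid algebra, since it has embedding dimension two while its value semigroup needs three generators.
\end{example}

This ring is not $F$-split, and we do not know the answer to the following.

\begin{question}
Is every ring $R$ as in Corollary \ref{cor:nonnormal} the completion of a seminormal monoid algebra?
\end{question}

\end{document}
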